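\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\del}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\ind}{\mathfrak{i}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\KK}{K(\mathrm{links},\ast)}

\begin{document}

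\title{Murasugi sum and extremal knot Floer homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K18, 57R58}

\begin{abstract}
We prove a K\"unneth formula for the extremal knot Floer complex of a Murasugi sum, together with its map to the Floer complex of the ambient manifold. It holds over the integers and in every closed oriented three-manifold, extending results of Cheng, Hedden and Sarkar for $\F_2$ and $S^3$. We then show that the coefficients matter: the reduced homology of any finite simplicial complex is a summand of the extremal group of a knot in $S^3$. In particular, knot Floer homology has torsion of every order. The same construction shows that $\tau$ depends on the field. Finally, every nonzero Laurent polynomial with non-negative integer coefficients is the Poincar\'e polynomial of the top group of a knot.
\end{abstract}

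\maketitle

\section{Introduction}

The \emph{Murasugi sum} glues two embedded surfaces along a polygon lying on a sphere that separates them. It originates in Murasugi's work on alternating links \cite{Mur}. Gabai proved that a sum has minimal genus, or is a fiber, exactly when the same is true of both summands \cite{Gab}.

Knot Floer homology detects both properties through its group in extremal Alexander grading. Ni showed that the dimension of this group over a field is multiplicative under Murasugi sum \cite{Ni1}; see also \cite{Juh}. For links in $S^3$ and coefficients in $\F_2$, Cheng, Hedden and Sarkar refined this to a graded isomorphism, and proved that $\tau$ equals the genus for a sum exactly when it does for both summands \cite[Theorems 1.1 and 1.2]{CHS}. Multiplicativity has since been established for top coefficients of several quantum invariants \cite{LNV1,LNV2}.

Our first result combines the two theorems of \cite{CHS} and removes the restrictions on the coefficients and on the manifold. A \emph{Seifert surface} will be a compact oriented surface $R$ without closed components in a closed connected oriented three-manifold $Y$. Let $L=\del R$ have $l$ components, and put $\ind(R)=(l-\chi(R))/2$. Let $\cC(R)$ be the hat knot Floer complex of $L$ over $\Z$, with the Alexander filtration determined by $[R]$ and with Maslov gradings raised by $l-1$. The \emph{extremal map}
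\[
\iota_R\colon \cE(R)\hookrightarrow\cC(R)
\]
is the inclusion of the filtration level $-\ind(R)$. Thus $H_*\cE(R)=\HFK(L,-\ind(R))[l-1]$, where $[j]$ raises gradings by $j$. Two chain maps are \emph{stably equivalent}, written $\sim$, if they become isomorphic in the homotopy category after direct summands are added to their targets. Stable equivalence preserves the homotopy type of the source and, with any coefficients, the kernel of the map on homology.

\begin{thm}\label{thm:sum}
Let $R\subset Y_1\#Y_2$ be a Murasugi sum of Seifert surfaces $R_1\subset Y_1$ and $R_2\subset Y_2$. Then, with integer coefficients,
\[
\iota_R\sim\iota_{R_1}\otimes\iota_{R_2}.
\]
The equivalence matches the $\Spinc$ structure $\spc_1\#\spc_2$ with $(\spc_1,\spc_2)$. It preserves relative Maslov gradings, and absolute ones when $\spc_1$ and $\spc_2$ are torsion. In particular,
\[
H_*\cE(R)\cong \big(H_*\cE(R_1)\otimes H_*\cE(R_2)\big)\oplus
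\operatorname{Tor}\big(H_*\cE(R_1),H_*\cE(R_2)\big)[1],
\]
and over every field the graded rank of $(\iota_R)_*$ is multiplicative.
\end{thm}

The proof keeps two devices of \cite{CHS}: localization of holomorphic disks, and handleslides to determine the absolute grading. Our diagrams, however, are modeled on the open book diagrams of Honda, Kazez and Mati\'c \cite{HKM}, which Baldwin and Vela-Vick used to study fibered knots \cite{BVV}. In them, the whole complex of the sum is a tensor product.

One should ask whether the Tor term ever appears in $S^3$. The next theorem shows that it does, and that the extremal map can be very complicated.

\begin{thm}\label{thm:universal}
Let $X$ be a non-empty finite simplicial complex with nonzero reduced homology, and let $\sigma$ be a maximal simplex, of dimension $d$. There is a knot in $S^3$ with a minimal genus Seifert surface $R$ such that, for some complex $F$,
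\[
\iota_R\ \sim\ \big(\sigma^*\oplus0\colon\ \widetilde C_*(X)[-d]\oplus F\longrightarrow\Z\big).
\]
Here $\widetilde C_*(X)$ is the augmented chain complex, and $\sigma^*$ reads off the coefficient of $\sigma$.
\end{thm}

Call $\HFK(K,g(K))$ the \emph{top group} of a knot $K$.

\begin{cor}\label{cor:torsion}
Every finitely generated graded abelian group is a direct summand of the integral top group of a knot in $S^3$. Every finite abelian group embeds in $\HF^+(Y;\Z)$ for some integer homology sphere $Y$.
\end{cor}

So the plain tensor product formula of \cite{CHS} is false over $\Z$. The condition in their second theorem also depends on the coefficients. Write $\tau_\F$ for the invariant of \cite{OStau,Ras} defined over a field $\F$.

\begin{thm}\label{thm:tau}
For every integer $q\ge2$ there are knots $K_q,K_q'\subset S^3$ such that, for every field $\F$,
\[
\big(g(K_q)-\tau_\F(K_q),\ g(K'_q)-\tau_\F(K'_q)\big)=
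\begin{cases}(0,1)&\text{if $q=0$ in $\F$,}\\ (1,0)&\text{otherwise.}\end{cases}
\]
Hence the concordance homomorphisms $\tau_\Q,\tau_{\F_2},\tau_{\F_3},\tau_{\F_5},\dots$ are linearly independent.
\end{thm}

To our knowledge, no knot in $S^3$ was previously known to have torsion in $\HFK$, or to have field-dependent $\tau$; compare the open problems in \cite[Chapter 17]{OSS}. Jabuka and Mark found torsion in $\HF^+$ of a surface times a circle \cite{JM}, and Rasmussen's invariant is known to depend on the field \cite{LZ}. We produce $X$ as the independence complex of a graph. Such complexes appeared earlier in extreme Khovanov homology \cite{GMS}, where only bipartite circle graphs arise; here the graph is arbitrary.

For torsion-free groups we get a complete answer, which settles \cite[Question 1.4]{CHS} affirmatively.

\begin{thm}\label{thm:geography}
Every nonzero finitely generated graded free abelian group is the integral top group of a knot in $S^3$.
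\end{thm}

Let $\KK$ be the group of \cite{CHS}. It is generated by links in $S^3$, with relations $[L_1*L_2]=[L_1]+[L_2]$ for sums along surfaces of minimal index. The Poincar\'e polynomial of the top group over $\F_2$ gives a homomorphism $P$ to the group $\Q^\times_{>0}(t)$ of quotients of nonzero polynomials with non-negative rational coefficients. The minimal first Betti number of a Seifert surface gives a homomorphism $B^{\min}_1$ to $\Z$.

\begin{cor}\label{cor:K}
The homomorphism $P\oplus B_1^{\min}\colon\KK\to\Q^\times_{>0}(t)\oplus\Z$ is surjective, and its kernel has infinite rank. The kernel of evaluation at $t=1$ on the image of $P$ also has infinite rank.
\end{cor}

This answers Question 1.9 of \cite{CHS} negatively and their Question 1.10 affirmatively. Evidence for the negative answer appears in \cite{LNV1,OSMS}.

Two problems remain open. We do not determine the isomorphism type of $\KK$. Nor do we determine exactly which groups with torsion are top groups. Not all of them are, since a top group has positive rank.

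\medskip
\noindent\textbf{Outline:} Section~\ref{sec:diagrams} introduces pinned Heegaard diagrams and constructs them for Murasugi sums and for surfaces described by systems of arcs. Section~\ref{sec:moves} shows that any pinned diagram computes the extremal map. Section~\ref{sec:main} proves the results above.

\section{Heegaard diagrams pinned to Seifert surfaces}\label{sec:diagrams}

\subsection{Heegaard diagrams}
A Heegaard diagram $\cH=(\Sigma,\al,\be,w)$ for $Y$ has $k$ basepoints, one in each component of $\Sigma\sm\al$ and one in each component of $\Sigma\sm\be$. We orient $\Sigma$ as the boundary of the $\al$-handlebody. A domain is \emph{empty} if it has multiplicity zero at every basepoint. All diagrams are admissible, meaning that zero is the only non-negative empty periodic domain.

Let $\cC(\cH)$ be the complex over $\Z$ that counts holomorphic disks with empty domain, with its usual Maslov grading raised by $k-1$. Its homology is $\widehat{\HF}(Y)\otimes(\Z\oplus\Z[1])^{\otimes(k-1)}$. We use the canonical orientations of Abouzaid and Manolescu \cite{AM}, which come from the Lie group Pin structures on the Heegaard tori. For knots in $S^3$ and for homology spheres, all choices of orientations give the same groups. All equivalences below respect $\Spinc$ structures and Maslov gradings.

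At a crossing $c$ of an $\al$ curve with a $\be$ curve, two opposite quadrants are \emph{outgoing} and the other two are \emph{incoming}. The names are fixed by the identity
\begin{equation}\label{eq:corner}
[c\in\x]-[c\in\y]=\mathrm{out}_c(D)-\mathrm{in}_c(D)
\end{equation}
for a domain $D$ from $\x$ to $\y$. Here $[\,\cdot\,]$ is $1$ or $0$ as the statement is true or false, and the terms on the right are sums of multiplicities. We use three standard facts \cite{OSlinks,Ras,Lip}, with signs as in \cite{AM}.

\begin{enumerate}[leftmargin=*,label=(F-\arabic*)]
\item\label{F:inv} \emph{Invariance.} Isotopies and handleslides that avoid the basepoints, and stabilizations, induce homotopy equivalences. If they avoid some further marked points, then the maps and homotopies respect the filtration defined by those points. A generator whose coordinates are untouched by an isotopy or handleslide keeps its $\Spinc$ structure and grading, as one sees from the small triangles of index zero.
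\item\label{F:loc} \emph{Localization.} Suppose that all non-negative empty domains between the generators in question vanish on a subsurface. Then disks may be counted in its complement. A coordinate in the subsurface is constant and may be dropped, and a splitting of the complement into two parts gives a tensor product of complexes. This holds with signs, because the Lie group Pin structure on a product of tori is the product structure.
\item\label{F:poly} \emph{Polygons.} An embedded empty $2n$-gon with convex corners, containing no other coordinates, has index one and contributes $\pm1$. If a small $\al$ circle and a small $\be$ circle surround the same basepoint and meet twice, the two empty bigons between them cancel.
\end{enumerate}

\subsection{Knot Floer homology}
A diagram for $L=\del R$ has, in addition, $k$ markings $z$. They define the Alexander filtration $A$ on $\cC(\cH)$. Its filtered homotopy type depends only on $L$, $[R]$ and the number of basepoints on each component of $L$. When $k=l$ we obtain $\cC(R)$.

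Suppose that $R$ lies in $\Sigma$, with the orientation opposite to that of $\Sigma$. Suppose also that along $L$ one meets a $w$, then only $\al$ curves, then a $z$, then only $\be$ curves, then the next $w$, and so on. Then
\begin{equation}\label{eq:alex}
A(\x)=\ind(R)-|\x\cap R|.
\end{equation}
This is \cite[Proposition 2.6]{CHS} with $z$ and $w$ exchanged, an exchange that reverses $L$ and replaces $A$ by $l-k-A$. The proof there evaluates a relative Chern class on $R$ using \cite[Lemma 3.9]{Juh}, and is valid in any $Y$.

\subsection{Pinned diagrams}

\begin{defn}
A \emph{pinned diagram} is a Heegaard diagram $\cH$ together with an embedded graph $G\subset\Sigma$ whose vertices are the basepoints, subject to two conditions.
\begin{itemize}[leftmargin=*]
\item Each edge $e$ meets the curves at a single crossing $c_e\in\al_e\cap\be_e$, called a \emph{pinned point}, and runs through its two outgoing quadrants.
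\item Different edges meet different curves.
\end{itemize}
The diagram is \emph{pinned to} $R$ if $R$ is a regular neighborhood of $G$ in $\Sigma$, with the orientation opposite to that of $\Sigma$. Let $\cE(\cH,G)\subset\cC(\cH)$ be spanned by the generators that contain every pinned point.
\end{defn}

An empty domain vanishes on the outgoing quadrants at $c_e$. So \eqref{eq:corner} has the following consequences.
\begin{itemize}[leftmargin=*]
\item The generators containing $c_e$ span a subcomplex. Hence so does $\cE(\cH,G)$.
\item A non-negative empty domain between two generators containing $c_e$ vanishes near $c_e$. It therefore has no boundary on $\al_e$ or $\be_e$.
\item The number of pinned points missing from a generator is the filtration defined by extra markings placed in the incoming quadrants. By \ref{F:inv}, moves that avoid $G$ and these markings preserve the pair $(\cE(\cH,G),\cC(\cH))$ up to homotopy.
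\end{itemize}

\subsection{Murasugi sum}\label{sec:murasugi}
We regard the summing polygon as a disk $\Pi$ with disjoint arcs $\ell_1,\dots,\ell_{2n}$ in cyclic order on its boundary. The rest of $R_1$ is attached to $\Pi$ along the odd arcs, and the rest of $R_2$ along the even arcs. We number the summands so that $R_2$ is added on the negative side of $R_1$. Put
\[
Q=\Pi\times[0,1],\qquad O_j=\ell_j\times[0,1],\qquad
\Lambda=\del Q\sm\bigcup_j\operatorname{int}O_j .
\]
Thus $\Lambda$ is a sphere with $2n$ holes.

\begin{enumerate}[leftmargin=*,label=(M-\arabic*)]
\item Choose a spine $G_1$ of $R_1$ with a vertex $w_0\in\Pi$, meeting $\Pi$ in parts of $n$ distinct edges, one through each odd $\ell_j$. Across the band of each edge $e$ draw two cocores $a_e,b_e$, disjoint from $\Pi$. Let them cross once, on $e$, so that $e$ runs through the outgoing quadrants. For the edge through $\ell_j$, put them just beside $\ell_j$.

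\item Thicken $R_1=R_1\times\{0\}$ on its negative side to $V=R_1\times[0,1]\supset Q$. Put $S=R_1\cup(Q\cap\del V)$, and let $W=S\times[0,1]$ be a collar of $S$ outside $V$. The closure of $Y_1\sm(V\cup W)$ is a connected cobordism from its intersection with $W$ to its intersection with $V$. Decompose it into one- and two-handles. The middle level, together with $S$, is a Heegaard surface $\Sigma_1$, with $W$ on the $\al$ side and $V$ on the $\be$ side.

\item The $\be$ curves are the attaching circles of the two-handles and the boundaries of the disks $b_e\times[0,1]\subset V$. The $\al$ curves are the belt circles of the one-handles and the boundaries of the disks $a\times[0,1]\subset W$. Here $a$ runs over the arcs $a_e$ and over $n-1$ disjoint arcs in $\Pi\times\{1\}$ that join $O_1,O_3,\dots,O_{2n-1}$ in a chain. These arcs cut $S$ into disks, one for each vertex of $G_1$. After finger moves outside $S$ to achieve admissibility, we have a diagram $\cH_1$ pinned to $R_1$.

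\item Construct $(\cH_2,G_2)$ in the same way, exchanging $\al$ with $\be$, odd with even, and negative with positive. Remove the interior of $Q$ from $Y_1$ and $Y_2$, and glue along $\del Q$. This gives $Y_1\#Y_2$, and $R_1\cup R_2$ is the Murasugi sum $R$. The surface
\[
\Sigma=\Lambda\cup(\Sigma_1\sm\del Q)\cup(\Sigma_2\sm\del Q),
\]
with all the curves of $\cH_1$ and $\cH_2$, forms a diagram $\cH$. Its $\al$-handlebody is that of $\cH_1$, joined along the even disks $O_j$ to that of $\cH_2$ with $Q$ removed. The $\be$-handlebody is described symmetrically. The graph $G=G_1\cup_{w_0}G_2$ pins $\cH$ to $R$.
\end{enumerate}

Write $\al^i,\be^i$ for the curves coming from $\cH_i$. The curves meet $\Lambda$ only in a chain of $\al^1$ arcs joining the odd holes and a chain of $\be^2$ arcs joining the even holes. The boundary of each odd hole is parallel to a $\be^1$ curve, and that of each even hole to an $\al^2$ curve. Admissibility of $\cH$ is checked in the proof of Theorem~\ref{thm:sum}.

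\subsection{Arc diagrams}\label{sec:arcs}

\begin{defn}
An \emph{arc diagram} $\cA$ is a compact connected oriented surface $T$ with non-empty boundary, carrying the following data.
\begin{itemize}[leftmargin=*]
\item A possibly empty set of pairs of simple closed curves $\al^0_j,\be^0_j$. The two curves of a pair meet once, and different pairs are disjoint.
\item Embedded arcs $u_i,v_i$ for $1\le i\le m$, starting at distinct points of $\del T$, with $u_i$ and $v_i$ ending at a common interior point $z_i$.
\end{itemize}
The $u_i$ and $\al^0_j$ are pairwise disjoint, and so are the $v_i$ and $\be^0_j$. The two families are transverse away from the points $z_i$. An \emph{inner region} is a complementary region of the arcs and curves that does not meet $\del T$.
\end{defn}

An arc diagram yields a pinned diagram for $S^3$, as follows.

\begin{enumerate}[leftmargin=*,label=(A-\arabic*)]
\item\label{A:book} Write $T$ as the connected sum of a surface $T_0$ with tori, one for each pair $\al_j^0,\be_j^0$. Choose an open book $(T_0,\psi)$ of $S^3$ obtained from the disk by positive stabilizations. Every handle decomposition of $T_0$ gives one. Take the diagram of \cite{HKM} on $T_0\cup-T_0$. Its curves are $\al_e=a_e\cup a_e$ and $\be_e=\psi(b_e)\cup b_e$, for a basis of arcs $a_e$ with pushoffs $b_e$. It has one basepoint $w$, and is pinned along a spine $G_0$ of $-T_0$. It represents $-S^3\cong S^3$, and is pinned to the mirror image $R_0$ of the page, which is an iterated plumbing of negative Hopf bands. Stabilize the copy $T_0$ to $T$, with new curves $\al^0_j,\be^0_j$. Arrange that the arcs $u_i,v_i$ start in the region of $w$.

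\item\label{A:finger} Let $Z_i$ be a small disk about $z_i$. Push the curves $\al_e$ off $u_i\cup Z_i$ by finger moves along $u_i$. Push the curves $\be_e$ off $v_i\cup Z_i$ by finger moves along $v_i$.

\item Attach a tube with one foot at the start of $u_i$, just inside $T$, and the other foot on $u_i$ inside $Z_i$. Close up $u_i$ through the tube to a curve $\al_i$, and let $\be_i'\subset Z_i$ be a small circle around the second foot. In the same way, attach a tube for $v_i$, with curves $\be_i$ and $\al_i'$. These moves are stabilizations. Let $\theta_i$ be the pair of points $\al_i\cap\be_i'$ and $\al_i'\cap\be_i$.

\item Push $\al_i'$ across $\be_i'$ inside $Z_i$, creating a bigon $B_i$ from a crossing $d_i$ to a crossing $c_i$. The outgoing quadrants at $c_i$ lead into the two tubes. So there is a loop based at $w$ that runs through both tubes and meets the curves only at $c_i$. Add these $m$ loops to $G_0$ to obtain a graph $G$.
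\end{enumerate}

Call the resulting diagram $\cH_\cA$. It has no nonzero empty periodic domains. It is pinned by $G_0$ to $R_0$, and by $G$ to a connected surface $R_\cA$ obtained from $R_0$ by attaching $m$ bands. Put
\[
\cE_\cA=\cE(\cH_\cA,G)\ \subset\ \cC_\cA=\cE(\cH_\cA,G_0).
\]
We omit the pinned points of $G_0$ when writing generators. A generator of $\cC_\cA$ contains, for each $i$, exactly one of $c_i$, $d_i$ and $\theta_i$. It lies in $\cE_\cA$ when it contains every $c_i$.

A non-negative empty domain between generators of $\cC_\cA$ has no boundary on the curves $\al_e,\be_e$, and it vanishes on $-T_0$. Hence \emph{it is a sum of inner regions and bigons $B_i$}. In $\cH_\cA$, a vertex $z_i$ of an inner region is replaced by three corners: one point of $\theta_i$, then $c_i$ or $d_i$, then the other point of $\theta_i$.

\section{Certain local moves}\label{sec:moves}

We first show that a pinned point between two different basepoints can be erased.

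\begin{lem}\label{lem:erase}
Let $\cH'$ contain an arc that joins two different basepoints $w,w'$ and meets the curves only at a crossing $c\in\al_0\cap\be_0$, through its outgoing quadrants. Let $\cH$ be obtained by erasing $\al_0$, $\be_0$ and $w'$. Then $\x\mapsto\x\times c$ identifies $\cC(\cH)$ with the subcomplex of $\cC(\cH')$ spanned by the generators containing $c$. Up to homotopy, this subcomplex is a direct summand.
\end{lem}

\begin{proof}
The non-negative empty domains between generators containing $c$ are exactly the non-negative empty domains of $\cH$. So \ref{F:loc} identifies the complexes.

Put a marking in each incoming quadrant at $c$. The component of $\Sigma\sm\al$ containing $w'$ is planar and contains exactly one of the two markings. Only one side of $\al_0$ lies on its boundary, since the other side faces $w$. Slide $\al_0$ over each of the other boundary circles of this component. It now bounds a disk containing $w'$ and that marking, and we shrink it to a small circle. Do the same with $\be_0$, which ends up surrounding $w'$ and the other marking. These moves avoid $c$, the basepoints and the markings. By \ref{F:inv} they preserve the pair of complexes up to homotopy, and they preserve the grading of each $\x\times c$.

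Now $\al_0$ and $\be_0$ are small circles around $w'$ in the region of $w$. They meet at $c$ and at one other point $d$. By \ref{F:loc} and \ref{F:poly}, the complex is the direct sum of $\cC(\cH)\times c$ and $\cC(\cH)\times d$. With our normalization, $\x\times c$ has the same grading as $\x$.
\end{proof}

In particular, composing a map to $\cC(\cH)$ with the inclusion in $\cC(\cH')$ does not change its stable equivalence class.

\begin{thm}\label{thm:pinned}
If $(\cH,G)$ is pinned to $R$, then $\iota_R$ is stably equivalent to the inclusion $\cE(\cH,G)\hookrightarrow\cC(\cH)$.
\end{thm}

\begin{proof}
\emph{Step 1: subdividing the graph.} To subdivide an edge $e$, add parallel copies of $\al_e$ and $\be_e$ that cross on $e$ next to $c_e$, and put a new basepoint between the two crossings. By Lemma~\ref{lem:erase}, this does not change the stable class of the inclusion. We divide every edge into three parts in this way. From now on $G$ denotes the subdivided graph. It has $k$ vertices and $k-\chi(R)$ edges.

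Let $N$ be a regular neighborhood of $G$, so that $L=-\del N$. Along each side of the band of an edge $e$, the link crosses first $\al_e$ and then $\be_e$. Between bands it passes through a corner at a vertex.

Choose one corner at each vertex and call it a \emph{stop}. At an original vertex the choice is arbitrary. At a new vertex, choose the corner where $L$ passes from the middle third of the original edge to an outer third. Both sides of each original band then contain a stop, so every component of $L$ contains one.

Write $e\to e'$ if $L$ passes from $e$ to $e'$ through a corner that is not a stop. \emph{This relation has no directed cycle.} Indeed, no arrow leaves a middle third. The outer thirds at an original vertex form a linear chain, because the stop breaks their cyclic order, and no arrow joins two different chains.

\emph{Step 2: passing to a link diagram.} Let $N'$ be a slightly larger neighborhood of $G$. Move each basepoint, within its region, to the corresponding stop on $\del N'$. Between consecutive stops the link crosses
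\[
\al_{e_1},\be_{e_1},\al_{e_2},\be_{e_2},\dots,\al_{e_r},\be_{e_r},
\qquad\text{where } e_1\to e_2\to\dots\to e_r.
\]
Push these $\be$ curves forward along $\del N'$, by finger moves outside $N$, until all of them come after all of these $\al$ curves. Place a marking $z$ between the two groups. The isotopy preserves the pair $(\cE(\cH,G),\cC(\cH))$ up to homotopy. The result is a diagram for $L$ to which \eqref{eq:alex} applies, with $R=N'$.

Each new crossing in $N'$ lies in $\be_e\cap\al_{e'}$, where there is a directed path of positive length from $e$ to $e'$. A generator has at most $k-\chi(R)$ coordinates in $N'$. If it has that many, then they define a permutation of the edges. Since there are no directed cycles, these coordinates must be the pinned points. By \eqref{eq:alex}, therefore, $\cE(\cH,G)$ is the Alexander filtration level
\[
\ind(R)-(k-\chi(R))=-\ind(R)-(k-l),
\]
and all lower levels are zero.

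\emph{Step 3: removing the extra basepoints.} By invariance, we may replace this link diagram by one obtained from a diagram with $l$ pairs of basepoints by $k-l$ moves of the following kind. From a link diagram $\cK$, form $\cK'$ by replacing one basepoint $w$ with two small overlapping circles, one of each type. Put a new $z$ in their common lens and a basepoint $w$ in each crescent. Let $c$ be the crossing at which the crescents are outgoing, and $d$ the other crossing. Then
\[
A(\x\times d)=A(\x),\qquad A(\x\times c)=A(\x)-1.
\]
A non-negative empty domain between two generators containing $d$ vanishes near $d$, just as for $c$. So the filtration levels $F_s$ of $\cK$ and $F'_s$ of $\cK'$ fit into exact sequences
\[
0\longrightarrow F_{s+1}\xrightarrow{\ \times c\ }F'_s\longrightarrow F_s[1]\longrightarrow0.
\]
Suppose that $F'_s$ is acyclic for all $s<t-1$. Induction on $s$, starting from $F_s=0$ for $s\ll0$, shows that $F_s$ is acyclic for all $s<t$. Hence $F_t\to F'_{t-1}$ is a homotopy equivalence. By Lemma~\ref{lem:erase}, the inclusions $F_t\subset\cC(\cK)$ and $F'_{t-1}\subset\cC(\cK')$ are stably equivalent. Applying this $k-l$ times proves the theorem.
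\end{proof}

\section{Main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
We use the diagrams of Section~\ref{sec:murasugi}. In $\cH$, the curves $\be^1$ meet only the curves $\al^1$, and the two families have the same size. So every generator is a product $\x^1\times\x^2$ of generators of $\cH_1$ and $\cH_2$, and has no coordinate in $\Lambda$.

Let $D$ be a domain between two generators. It has no corners in $\Lambda$, so $\del D$ has a constant coefficient along each arc of the two chains. The circle $\del O_1$ meets only the first arc of the $\al^1$ chain, so that arc has coefficient zero. Going around $\del O_3$ shows that the second arc has coefficient zero, and so on. The same argument applies to the $\be^2$ chain. Hence $D$ is constant on $\Lambda$, where it equals its multiplicity at $w_0$. The same is true in $\cH_1$ and $\cH_2$.

Thus the empty domains of $\cH$ are precisely the disjoint unions of empty domains of $\cH_1$ and $\cH_2$. It follows that $\cH$ is admissible, and \ref{F:loc} gives
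\begin{equation}\label{eq:tensor}
\cC(\cH)=\cC(\cH_1)\otimes\cC(\cH_2),\qquad
\cE(\cH,G)=\cE(\cH_1,G_1)\otimes\cE(\cH_2,G_2).
\end{equation}

It remains to compare $\Spinc$ structures and gradings. The odd holes and the $\al^1$ chain lie in a disk in $\del Q\sm\{w_0\}$. So do the even holes and the $\be^2$ chain. Isotope the second disk off the first within $\del Q\sm\{w_0\}$, never letting two holes collide. When an even hole passes through an $\al^1$ arc, that arc is slid over the $\al^2$ curve parallel to the hole. When a $\be^2$ arc passes over an odd hole, it is slid over a $\be^1$ curve. None of these moves touches a coordinate of $\x^1\times\x^2$.

The final diagram is the ordinary connected sum of $\cH_1$ and $\cH_2$ at $w_0$. There $\Spinc$ structures and Maslov gradings add. Our grading shifts add too, since the numbers of basepoints satisfy $k-1=(k_1-1)+(k_2-1)$. By \ref{F:inv}, the identification \eqref{eq:tensor} respects $\Spinc$ structures and gradings. Theorem~\ref{thm:pinned} now gives $\iota_R\sim\iota_{R_1}\otimes\iota_{R_2}$. The remaining assertions follow from the algebraic K\"unneth theorem.
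\end{proof}

We next identify the extremal map of the surface associated to an arc diagram.

\begin{prop}\label{prop:arc}
For every arc diagram $\cA$, the homology of $\cC_\cA$ is $\Z$, in degree zero. The inclusion $\cE_\cA\subset\cC_\cA$ is stably equivalent to $\iota_{R_\cA}$, and also to $\iota_R$ for a Seifert surface $R$ of a knot in $S^3$. If $H_*(\cE_\cA)\neq0$, then $R$ has minimal genus.
\end{prop}

\begin{proof}
For a single Hopf band, the diagram in \ref{A:book} has genus one and one crossing \cite{HKM}. So the extremal map of the negative Hopf band is stably equivalent to the identity of $\Z$ in degree zero. By Theorem~\ref{thm:sum}, plumbing a negative Hopf band never changes the stable class of the extremal map. In particular $\iota_{R_0}\sim\mathrm{id}_\Z$.

The complex $\cC(\cH_\cA)$ has homology $\widehat{\HF}(S^3)=\Z$. Theorem~\ref{thm:pinned}, applied to $G_0$, therefore shows that $\cC_\cA\subset\cC(\cH_\cA)$ is a homotopy equivalence. Applied to $G$, it identifies $\iota_{R_\cA}$.

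To obtain $R$, plumb negative Hopf bands along arcs joining different boundary components until the boundary is connected. The last assertion holds because knot Floer homology vanishes in Alexander gradings below minus the genus.
\end{proof}

The following observation lets us avoid computing signs.

\begin{lem}\label{lem:signs}
Take the augmented chain complex of a finite simplicial complex, or the cellular chain complex of a cube. Any differential with the same matrix entries up to sign becomes the standard one after changing the signs of some basis elements.
\end{lem}

\begin{proof}
Form a cubical complex with a vertex for each basis element and a cube for each interval in the poset of basis elements. It is contractible. In the first case it is a union of faces of a unit cube, all containing the origin, and in the second case it is a subdivided cube. The ratio of the two systems of signs is a $\{\pm1\}$-valued $1$-cochain on this complex. It is a cocycle because both differentials square to zero. Hence it is a coboundary.
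\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Replace $X$ by its barycentric subdivision, and $\sigma$ by a $d$-simplex inside it. Now $X$ is flag: a set of vertices spans a simplex whenever each pair of them does. Let $\Gamma$ be the graph on the vertices of $X$ in which two vertices are adjacent when they do \emph{not} span an edge of $X$. The simplices of $X$, including the empty one, are the independent sets of $\Gamma$. Since $X$ is not a cone, $\Gamma$ has no isolated vertex.

Call an edge of $\Gamma$ \emph{remote} if neither endpoint lies in $\sigma$. By maximality, each vertex outside $\sigma$ is adjacent to a vertex of $\sigma$. Adding parallel copies of such edges does not change the independent sets. So we may choose a cyclic order of the edges at each vertex in which every remote edge is preceded and followed by non-remote ones.

\emph{Step 1: the arc diagram.} For each vertex $\nu$ take an oriented $2\deg(\nu)$-gon $\Delta_\nu$, with sides alternately of type $u$ and type $v$. Regarding these as $\al$ and $\be$ sides, the corners are alternately incoming and outgoing. Label the incoming corners by the edges at $\nu$, in their cyclic order.

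For each edge $f$, identify the two corners labeled $f$ to a crossing $x_f$, with the two polygons in opposite quadrants. The four sides at $x_f$ join up to two arcs $u_f$ and $v_f$. Prolong these arcs slightly, so that the outgoing corners also become crossings. Then complete the arcs as follows.
\begin{itemize}[leftmargin=*]
\item If $f$ is remote, close up $u_f$ and $v_f$ with new disjoint arcs. The resulting curves meet once, at $x_f$. By the choice of cyclic orders, the pairs for different remote edges are disjoint. These are the pairs $\al^0_j,\be^0_j$.
\item Let $\mathcal P$ be the set of outgoing corners of the polygons $\Delta_\nu$ with $\nu\in\sigma$. For $p\in\mathcal P$, prolong the two arcs through $p$ until they meet at a new point $z_p$. Fill in the resulting loop with a disk $\rho_p$, occupying the quadrant at $p$ opposite to $\Delta_\nu$.
\end{itemize}
Each arc belonging to a non-remote edge now has exactly one end at a point $z_p$. Let $T$ be an oriented regular neighborhood of the whole configuration, made connected by boundary sums, and run the other ends to $\del T$. This is an arc diagram $\cA$, with pairs of arcs indexed by $\mathcal P$. Its inner regions are the $\Delta_\nu$ and the $\rho_p$.

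In $\cH_\cA$, the region $\rho_p$ is a rectangle. It has an outgoing corner at $p$, so its opposite corner is also outgoing and must be $d_p$. Its incoming corners are the two points of $\theta_p$. By \eqref{eq:corner}, a domain
\[
D=\sum_\nu n_\nu\Delta_\nu+\sum_p (r_p\rho_p+b_pB_p)
\]
from $\x$ to $\y$ satisfies the equality of $0$-chains
\begin{equation}\label{eq:chain}
\x-\y=\sum_\nu n_\nu\Big(o_\nu-\sum_{f\ni\nu}x_f\Big)
+\sum_p r_p(p+d_p-\theta_p)+\sum_p b_p(d_p-c_p),
\end{equation}
where $o_\nu$ is the sum of the outgoing corners of $\Delta_\nu$.

\emph{Step 2: the extremal complex.} If $\x$ and $\y$ lie in $\cE_\cA$, then \eqref{eq:chain} forces all $r_p$ and $b_p$ to vanish. For an independent set $I$, define a generator of $\cE_\cA$ by
\[
\x_I=\sum_pc_p+\sum_{\nu\in I}o_\nu+\sum_{f\cap I=\emptyset}x_f.
\]
Suppose a generator $\x$ of $\cE_\cA$ is joined to $\x_\emptyset$ by $\sum n_\nu\Delta_\nu$, with $n_\nu\in\Z$. The outgoing corners of $\Delta_\nu$ occur in $\x$ with coefficient $n_\nu$. For an edge $f$ joining $\nu$ to $\nu'$, the point $x_f$ occurs with coefficient $1-n_\nu-n_{\nu'}$. All these coefficients are $0$ or $1$, so $\x=\x_I$ for an independent set $I$. Hence the generators $\x_I$ span a direct summand of $\cE_\cA$. Let $F$ be spanned by the other generators.

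There is a non-negative empty domain from $\x_I$ to $\x_J$ exactly when $J\subset I$. It is the disjoint union of the polygons $\Delta_\nu$ with $\nu\in I\sm J$, and it has index $|I\sm J|$. By \ref{F:poly},
\[
\del\x_I=\sum_{\nu\in I}\pm\,\x_{I\sm\{\nu\}}.
\]
By Lemma~\ref{lem:signs}, this summand is $\widetilde C_*(X)$, up to a grading shift.

\emph{Step 3: the extremal map.} Let $p\in\mathcal P$ be a corner of $\Delta_\nu$. A generator cannot contain both $p$ and $\theta_p$, since they use the same curves. By \eqref{eq:chain}, the number $[p\in\x]+[\theta_p\subset\x]$ drops by $n_\nu$ along $D$. So the generators for which this number vanishes for some $p$ span a subcomplex of $\cC_\cA$. Let $\overline\cC$ be the quotient.

A generator of $\overline\cC$ contains, for each $p$, one of
\[
\{p,d_p\},\qquad\{p,c_p\},\qquad\theta_p.
\]
Only the curves of remote edges remain, so its other coordinates are the points $x_f$ with $f$ remote.

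For a domain between two such generators, every $n_\nu$ vanishes. For $\nu\in\sigma$ this was just shown. For $\nu\notin\sigma$ it holds because neither generator contains an outgoing corner of $\Delta_\nu$. The differential of $\overline\cC$ therefore counts only the bigons $B_p$, which replace $\{p,d_p\}$ by $\{p,c_p\}$, and the rectangles $\rho_p$, which replace $\{p,d_p\}$ by $\theta_p$. By \ref{F:poly} and Lemma~\ref{lem:signs}, $\overline\cC$ is the cellular chain complex of the cube $[0,1]^{\mathcal P}$. Its homology is $\Z$, generated by any vertex.

Let $\Theta$ be the generator of $\cC_\cA$ that contains every $\theta_p$. It contains no point $d_p$ and no outgoing corner of any $\Delta_\nu$. By \eqref{eq:chain} it is a cycle. It maps to a vertex of the cube, and $H_*(\cC_\cA)=\Z$ by Proposition~\ref{prop:arc}. Hence $\cC_\cA\to\overline\cC$ is a homotopy equivalence, and the vertices have degree zero.

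The only generator of $\cE_\cA$ with nonzero image in $\overline\cC$ is $\x_\sigma$, and its image is a vertex. So $\cE_\cA=\widetilde C_*(X)[-d]\oplus F$, and its inclusion in $\cC_\cA\simeq\Z$ is $\pm\sigma^*\oplus0$. Proposition~\ref{prop:arc} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
Let $H_*$ be a nonzero finitely generated graded abelian group. For large $d$, choose a wedge $X$ of spheres and Moore spaces with $\widetilde H^{d-j}(X)\cong H_j$ for all $j$. Triangulate it, and wedge on a $d$-simplex $\sigma$. Let $K$ be the knot given by Theorem~\ref{thm:universal}, with genus $g$ and mirror image $\overline K$. By duality \cite{OSknots},
\[
\HFK_j(\overline K,g)\cong\HFK{}^{-j}(K,-g),
\]
and the right side contains $\widetilde H^{d-j}(X)\cong H_j$ as a direct summand.

For the second statement, take a knot $K$ whose top group contains the given finite group. We may assume $g\ge2$, by summing with trefoils. Then $\HF^+(S^3_0(K),g-1)\cong\HFK(K,g)$ by \cite[Corollary 4.5]{OSknots}. Consider the $U$-equivariant exact sequence \cite[Theorem 9.1]{OSprop}
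\[
\HF^+(S^3)\longrightarrow\HF^+(S^3_0(K))\longrightarrow\HF^+(S^3_1(K)).
\]
The action of $U$ is surjective on $\HF^+(S^3)$ and nilpotent on the summand $\HF^+(S^3_0(K),g-1)$. So the first map has zero component in this summand, and the summand injects into $\HF^+(S^3_1(K))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tau}]
Let $X$ be a circle with a disk $D_1$ attached by a map of degree $q$. Let $X'$ be $X$ with a second disk $D_2$ attached by a map of degree one. Choose flag triangulations, and choose triangles $\sigma$ and $\sigma'$ in the interiors of $D_1\subset X$ and $D_2\subset X'$.

Over $\F$, the chain $D_1$ is a cycle of $X$ exactly when $q=0$ in $\F$. The $2$-cycles of $X'$ are the multiples of $D_1-qD_2$. So $\sigma^*$ is nonzero on homology exactly when $q=0$ in $\F$, and $\sigma'^*$ is nonzero on homology exactly when $q\ne0$ in $\F$.

Apply the construction in the proof of Theorem~\ref{thm:universal} to either pair, without further subdivision. We get a knot $K$ of genus $g$. By the definition of $\tau$, we have $\tau_\F(K)=-g$ exactly when the extremal map is nonzero on homology over $\F$. We will show that $\tau_\F(K)\le1-g$ for every $\F$. The mirror images of the two knots are then the required $K_q$ and $K'_q$.

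We use the notation of that proof, writing $\sigma$ for the chosen triangle in either case. Choose a vertex $\nu_0\in\sigma$ and an outgoing corner $p_0$ of $\Delta_{\nu_0}$. The link of $\nu_0$ is a circle. Deleting from $G$ the loop through $c_{p_0}$ pins $\cH_\cA$ to the surface $R^-$ obtained by cutting one band of $R_\cA$.

For $I\ni\nu_0$, let $\x'_I$ be $\x_I$ with $\{p_0,c_{p_0}\}$ replaced by $\theta_{p_0}$. These generators lie in the extremal complex of $R^-$. By \eqref{eq:chain}, the differential of $\x_I'$ only removes vertices other than $\nu_0$ from $I$. So they span a copy of the augmented chain complex of the link of $\nu_0$. The fundamental cycle of that circle maps to $\pm\x'_\sigma$ in $\overline\cC$, which is a vertex of the cube. Hence $\iota_{R^-}$ is nonzero on homology over every field.

Since $R^-$ is connected, the Hopf bands used to make $K$ can be plumbed away from the cut. Now cut that band in the Seifert surface of $K$, and plumb one more negative Hopf band to reconnect the boundary. This gives a genus $g$ surface bounded by a knot $J$. By Theorem~\ref{thm:sum}, its extremal map is nonzero over every field, so $\tau_\F(J)=-g$. The knots $K$ and $J$ differ by two band moves, so they cobound a genus one cobordism. The four-ball genus bound for $\tau$ \cite{OStau,Ras}, which holds over any field, gives $\tau_\F(K)\le1-g$.

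Finally, for primes $p$ and $q$, the homomorphism $\tau_{\F_p}-\tau_\Q$ takes the value $[p=q]$ on $K_q$. All the $\tau_\F$ take the value $1$ on the right-handed trefoil. This proves linear independence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geography}]
By Proposition~\ref{prop:arc} and mirror duality, it suffices to do the following. Given integers $m_1,\dots,m_n$ with $n\ge1$, we construct an arc diagram for which $\cE_\cA$ has zero differential and has generators in exactly these degrees.

In a round disk with center $z$, let $u$ be a radius. Let $v$ be another arc from the boundary to $z$, along which the distance to $z$ decreases. Let it cross $u$ at points $x_1,\dots,x_n$, in this order. By winding in either direction around $z$, we can prescribe the sign of each crossing. Let $T$ be a regular neighborhood of $u\cup v$.

This arc diagram has no inner regions. The complex $\cC_\cA$ is generated by $\Theta=\theta$, the pairs $\{x_j,d\}$, and the pairs $\x_j=\{x_j,c\}$. Its differential counts only the bigon from $d$ to $c$. So $\Theta$ generates the homology and has degree zero. The complex $\cE_\cA$ is generated by the $\x_j$ and has zero differential. The parity of the degree of $\x_j$ is determined by the sign of $x_j$, and changes with it. We choose the signs so that $\x_j$ has the parity of $m_j$.

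It remains to change the degrees by arbitrary even integers. Let $s_i$ be the segment of $v$ from $x_i$ to $x_{i+1}$, where $x_{n+1}=z$. Choose disjoint short arcs $\eta_i^\pm$ that start on $\del T$ on opposite sides of $s_i$, cross $s_i$ once, and end at points $q_i^\pm$. In \ref{A:book}, take the arcs $a_e,b_e$ disjoint from the $\eta_i^\pm$, and take $\psi$ to be the identity near them. Perform the finger moves \ref{A:finger} away from the points $q_i^\pm$.

Let $D_j$ be the empty domain from $\x_j$ to $\Theta$. It exists because the manifold is $S^3$, and it need not be non-negative. We compute its multiplicity at $q_i^\pm$ by walking along $\eta_i^\pm$ from $\del T$, where the multiplicity is zero. The curves $\al_e$ and $\be_e$ contribute nothing, since they have no corners in $T$ and have algebraic intersection zero with $\eta_i^\pm$. The coefficient of $\del D_j$ on $v$ is zero near the start of $v$, as one sees by walking around the foot of the tube there. It changes by one at $x_j$, and then stays constant until $v$ enters the small disk about $z$. With a suitable labeling of the two sides of $v$, we conclude that
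\[
n_{q_i^\pm}(D_j)=\pm[i\ge j].
\]

Now form a new arc diagram, with the same arcs, by connect summing $r_i^\pm\ge0$ tori to $T$ at $q_i^\pm$. Extend $\psi$ by the monodromy of the right-handed trefoil on each torus. The new open book is a boundary sum of the old one with trefoil fibers, taken along the arcs $\eta_i^\pm$. So it is again obtained by positive stabilizations. Extend the basis of arcs by two arcs for each torus, running along the $\eta_i^\pm$.

If we erase the new curves, the new Heegaard diagram is the old one with tori added at the points $q_i^\pm$ and in the region of $w$. There are still no inner regions, so $\Theta$ still has degree zero and $\cE_\cA$ still has zero differential. Extend $D_j$ over the tori with constant multiplicity, to a domain $D_j'$. It vanishes near the new pinned points. In Lipshitz's index formula \cite{Lip}, only the Euler measure changes. So the new degree of $\x_j$ is
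\[
\mu(D_j')=\mu(D_j)-2\sum_{i\ge j}(r_i^+-r_i^-).
\]
Choosing $r_i^+-r_i^-$ successively for $i=n,n-1,\dots,1$ makes this equal to $m_j$ for every $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:K}]
Theorem~\ref{thm:geography} shows that $P$ is surjective. The positive Hopf link $H$ has $P=1$ and $B_1^{\min}=1$, so $P\oplus B_1^{\min}$ is surjective too. The elements $(1+t^{2^j})/2$, for $j\ge0$, are multiplicatively independent and take the value $1$ at $t=1$. This proves the last assertion.

For a field $\F$, let $r_\F(L)$ be the dimension of $H_*(\cE(R)\otimes\F)$, where $R$ is a Seifert surface of minimal index for $L$. It is positive, because the integral extremal group has positive rank \cite{Ni2,Juh}. By Theorem~\ref{thm:sum}, the function
\[
\lambda_p=\log(r_{\F_p}/r_\Q)
\]
is a homomorphism on $\KK$ for every prime $p$. On a knot, it is positive if the top group has $p$-torsion, and zero otherwise.

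For each prime $p$, use Corollary~\ref{cor:torsion} to choose a knot $J_p$ with $p$-torsion in its top group. Use Theorem~\ref{thm:geography} to choose a knot $J_p'$ with torsion-free top group and $P(J'_p)=P(J_p)$. For a suitable integer $n_p$, the element
\[
y_p=[J_p]-[J'_p]-n_p[H]
\]
lies in the kernel of $P\oplus B_1^{\min}$. We have $\lambda_p(y_p)>0$, while $\lambda_{p'}(y_p)=0$ for all sufficiently large primes $p'$. Along a rapidly increasing sequence of primes, the matrix $(\lambda_{p'}(y_p))$ is therefore triangular with nonzero diagonal. The corresponding elements $y_p$ are linearly independent.
\end{proof}

\end{document}
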